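# The critical window of the Ising perceptron

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nakajima and Sun proved that the capacity of the Ising perceptron with $N$ spins is concentrated, and independent of the disorder law, up to $o(N)$. We prove that its fluctuations are $O(\sqrt N)$ for general hard constraints and subexponential disorder. For the classical half-space model we prove a matching lower bound at every margin, so its critical window has width $\Theta(\sqrt N)$. We also prove universality with error $\sqrt N(\log N)^{O(1)}$, which is optimal up to the logarithm.

## 1. Introduction

Let $\nu$ be a law on $\mathbb R$ with mean $0$, variance $1$, and $\int e^{|x|/B}\,d\nu\le2$ for some $B$. This includes all subgaussian laws with mean $0$ and variance $1$. Let $\xi,\xi^1,\xi^2,\dots$ be independent *rows* with law $\nu^{\otimes N}$, and let $g$ be a standard Gaussian vector in $\mathbb R^N$. For a Borel set $K\subseteq\mathbb R$ put
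$$H(x)=\{\sigma\in\{-1,1\}^N:\langle x,\sigma\rangle/\sqrt N\in K\},\qquad S_M=\bigcap_{a\le M}H(\xi^a),\qquad Z_M=|S_M|.$$
The *free energy* and the *capacity* are
$$F_M=\log\max(Z_M,1),\qquad T=\max\{M:Z_M>0\}.$$

Throughout, we assume one of the following.

* **(J)** $K$ has a jump: for some $\kappa\in\mathbb R$ and $r>0$, one of $(\kappa-r,\kappa)$, $(\kappa,\kappa+r)$ lies in $K$ and the other is disjoint from $K$.
* **(G)** $\nu$ is Gaussian, $K$ contains an interval of positive length, and $K^c$ has positive measure.

Condition (J) holds for every piecewise continuous $\{0,1\}$-valued activation $\mathbf 1_K$ that is not a.e. constant. Some regularity is needed for general $\nu$: if $K$ contains all real algebraic numbers, Rademacher constraints are vacuous.

### Previous results

Nakajima and Sun [NS], extending estimates of Talagrand [T1, T2], proved for subgaussian $\nu$ that $T$ is within $o(N)$ of a deterministic sequence that does not depend on $\nu$. They also showed that $\max(F_M,\delta N)$ has fluctuations $O_\delta(\sqrt N)$ for fixed $\delta>0$. This truncation hides the critical window.

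For half-spaces with Rademacher disorder, Xu [X] bounded the window by $O(N/(\log\log N)^{1/10})$. To my knowledge this is the best explicit bound in the literature for the half-space model. Altschuler [A2] proved concentration of a different quantity, the optimal margin.

For the symmetric model $K=[-\kappa,\kappa]$, where moment methods apply, the window is $O(\log N)$ [A1] and in fact $O(1)$ [SS] under Gaussian disorder. Free energy fluctuations of symmetric models are studied in [ALS, DGHL].

At first order, the limit of $T/N$ for $K=[0,\infty)$ was determined in [DS, H, S], and the limiting free energy at positive temperature in [O]. These results do not address the window. Gong and Li [GL] recently proved that typical solutions are isolated, a phenomenon that we use below.

### New results

Constants $c,C>0$ depend only on $K$ and $\nu$, and $N$ is large in terms of these.

**Theorem 1 (upper bound on the window).** We have $cN\le\mathbb ET\le CN$. For all $M\ge0$ and $t\ge0$,
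$$\mathbb P(|T-\mathbb ET|>t\sqrt N)+\mathbb P(|F_M-\mathbb EF_M|>t\sqrt N)\le Ce^{-ct^2}+Ce^{-cN^{1/6}}.$$
Moreover $\operatorname{Var}T\le CN$ and $\sup_M\operatorname{Var}F_M\le CN$.

**Theorem 2 (matching lower bound).** Let $K=[\kappa,\infty)$ with $\kappa\in\mathbb R$. For every $\delta>0$,
$$\limsup_{N\to\infty}\ \sup_x\ \mathbb P(|T-x|\le\delta\sqrt N)\le C\delta .$$
Hence $\operatorname{Var}T=\Theta(N)$. For fixed $\alpha>0$, also $\operatorname{Var}F_M=\Theta(N)$ uniformly in $\alpha N\le M\le\operatorname{median}(T)$.

Thus, for the half-space model and each fixed $\eta\in(0,1/2)$, there are $\Theta(\sqrt N)$ values of $M$ with $\eta\le\mathbb P(Z_M>0)\le1-\eta$.

**Theorem 3 (universality).** Let $K$ be a nonempty finite union of intervals of positive length, with $K^c$ of positive measure. Let $T^g,F^g_M$ refer to Gaussian disorder. Then
$$|\mathbb ET-\mathbb ET^g|+\sup_M|\mathbb EF_M-\mathbb EF_M^g|\le C\sqrt N(\log N)^{19}.$$
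The power of $N$ is optimal. For Rademacher $\nu$ and even $N$, at least one of $K=[0,\infty)$ and $K=(0,\infty)$ has $|\mathbb ET-\mathbb ET^g|\ge c\sqrt N$.

We also show that the free energy vanishes linearly at the capacity: $F_M\asymp(T-M)_+$ simultaneously for all $M$, up to an additive $O(\log^3N)$ (Proposition 8). We do not identify the limit law of $T$ or give a rate of convergence for $\mathbb ET/N$.

### Method

The "add one constraint" estimates of [T1, NS] require $Z_M\ge e^{\delta N}$, because a smaller set may lie in a tiny Hamming ball. Isolation of typical solutions rules this out for $S_M$. We combine it with an add-one estimate that requires only separation. The cost of one constraint then stays bounded in $L^2$ until $\log Z_M$ is polylogarithmic.

Apart from classical inequalities and limit theorems, the only external input is a central limit theorem from [FKLZ], used only for Theorem 3.

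## 2. Two elementary lemmas

Fix a parameter $L$ with
$$\log^3N\le L\le N^{1/3}.$$
No constant depends on $L$. Call a quantity *negligible* if it is at most $Ce^{-c\sqrt L}$. A negligible quantity times a fixed power of $N$ is negligible. Let $\mu_M$ be the uniform measure on $S_M$ when $S_M\neq\emptyset$, and let $\mathcal F_M$ be generated by $\xi^1,\dots,\xi^M$. We set $0/0=0$.

**Lemma 4.** There are constants $c_0,c>0$ and an integer $d_0\ge1$ such that:

(a) $\mathbb P(\sigma\in H(\xi))\le e^{-c_0}$ for all $\sigma$.

(b) If $\sigma,\tau$ have Hamming distance $d\in[d_0,cN]$, then $\mathbb P(\sigma\in H(\xi),\tau\notin H(\xi))\ge c\sqrt{d/N}$.

*Proof.* Assume (J). Part (a) follows from the Berry–Esseen theorem. For (b), reflect $\xi$ and $K$ if necessary so that $(\kappa,\kappa+r)\subseteq K$. Put $s=\sqrt{d/N}$, which we may assume is less than $r/3$. The two normalized inner products are $U+V$ and $U-V$, where $U,V$ are independent with variances $1-s^2$ and $s^2$. The event in (b) contains $\{|U-\kappa|<s,\ s<V<2s\}$. By Berry–Esseen this has probability at least $(cs-CN^{-1/2})(c-Cd^{-1/2})$, which suffices for large $d_0$.

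Assume (G). Part (a) is clear. Let $X_t=g_1\cos t+g_2\sin t$ and $D(t)=\mathbb P(X_0\in K,X_t\notin K)$. Stationarity gives $D(kt)\le kD(t)$. The Hermite expansion gives $D(t)\ge(1-\cos t)\operatorname{Var}\mathbf 1_K(g_1)$ for $0\le t\le\pi/2$. Taking $k=\lceil\pi/(4t)\rceil$ yields $D(t)\ge ct$ for $0<t\le\pi/4$. The probability in (b) is $D(t)$ with $\sin(t/2)=\sqrt{d/N}$. ∎

The next lemma uses the fact that adding a constraint satisfied by $\sigma$ can only increase its weight $1/Z_M$. Gong and Li [GL] exploit this monotonicity through Poissonization and the FKG inequality. We use a counting version.

**Lemma 5.** For each $\sigma$, let $R_\sigma\subseteq\{x:\sigma\in H(x)\}$ be a Borel set with $\mathbb P(\xi\in R_\sigma)\ge p>0$. Let $0<\eta\le1/2$ and $M\ge1$. Let $Z'$ count the $\sigma\in S_M$ for which at most $(1-2\eta)Mp$ of the rows $\xi^1,\dots,\xi^M$ lie in $R_\sigma$. Then
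$$\mathbb E[Z'/Z_M]\le2e^{-\eta^2Mp}.$$

*Proof.* Put $j=\lfloor(1-2\eta)Mp\rfloor$ and $k=\lfloor\eta Mp\rfloor$. For a $k$-subset $J\subseteq[M+k]$, let $E_{\sigma,J}$ be the event that $\sigma\in S_{M+k}$, all rows indexed by $J$ lie in $R_\sigma$, and at most $j$ of the other $M$ rows do. For a given $\sigma$, at most $\binom{j+k}k$ of these events occur. Hence
$$\binom{j+k}k\ \ge\ \sum_J\sum_\sigma\mathbb E\frac{\mathbf 1_{E_{\sigma,J}}}{Z_{M+k}}\ \ge\ \binom{M+k}kp^k\,\mathbb E\frac{Z'}{Z_M}.$$
For the second inequality, all $J$ contribute equally by exchangeability. For $J=\{M+1,\dots,M+k\}$, use $Z_{M+k}\le Z_M$ and integrate out the last $k$ rows. Therefore
$$\mathbb E[Z'/Z_M]\le\Big(\frac{j+k}{Mp}\Big)^k\le(1-\eta)^k\le2e^{-\eta^2Mp}.\qquad∎$$

## 3. Adding one constraint

Call $\sigma,\tau$ *$\varepsilon$-separated on* $I\subseteq[N]$ if they agree on at least $\varepsilon|I|$ coordinates of $I$ and disagree on at least $\varepsilon|I|$. When $I=[N]$ we omit it. A probability measure $\mu$ on the cube is *$\varepsilon$-spread* if two independent samples from it are $\varepsilon$-separated with probability at least $1-e^{-L/2}$. In this section $\varepsilon>0$ is fixed and constants may depend on it.

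**Lemma 6.** Suppose $n\le e^L$ points are pairwise $\varepsilon$-separated, and $1\le m\le N^{1/3}$. Then $[N]$ has a partition into $m$ blocks, with sizes in $[N/2m,2N/m]$, on each of which the points are pairwise $\varepsilon/4$-separated.

*Proof.* Assign the coordinates to blocks independently and uniformly. Let $D$ range over $[N]$ and the agreement and disagreement sets of all pairs. By Chernoff's bound, every $D$ meets every block in between $|D|/2m$ and $2|D|/m$ points, except with probability $2m(n^2+1)e^{-cN/m}<1$. ∎

**Lemma 7.** If $\mu$ is $\varepsilon$-spread, then
$$\mathbb P\big(\mu(H(\xi))\le e^{-w}\big)\le Ce^{-c\sqrt w}\qquad(0\le w\le L).$$

The reduction to separated samples below is Talagrand's [T1], and revealing the row block by block comes from [NS]. We steer into $K$ by a knockout tournament.

*Proof.* We may assume $w$ is large. Put $m=\lfloor w/10\rfloor$ and $n=2^m$. We claim that for pairwise $\varepsilon$-separated $\sigma^1,\dots,\sigma^n$,
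$$\mathbb P(\sigma^1,\dots,\sigma^n\notin H(\xi))\le Ce^{-c\sqrt m}.\tag{1}$$
Applied to independent samples from $\mu$, this gives
$$\mathbb E(1-\mu(H(\xi)))^n\le n^2e^{-L/2}+Ce^{-c\sqrt m}.$$
Since $(1-e^{-w})^n\ge1/2$ and $n^2\le e^{L/5}$, the lemma follows.

To prove (1), fix $[x_0-r,x_0+r]\subseteq K$ with $r>0$, and take blocks $I_1,\dots,I_m$ from Lemma 6. Set
$$Y_j(\sigma)=\sqrt{m/N}\sum_{i\in I_j}\xi_i\sigma_i,\qquad X_j(\sigma)=-x_0\sqrt m+\sum_{l\le j}Y_l(\sigma).$$
If $|X_m(\sigma)|\le r\sqrt m$, then $\sigma\in H(\xi)$. Play a knockout tournament among the $n$ points with a fixed bracket. In round $j$, the member of each pair with the smaller $|X_j|$ advances, with ties broken by index.

Consider a match in round $j$, conditionally on the earlier blocks. The players have known positions $x,x'$ and centered increments $Y,Y'$. These satisfy $\mathbb Ee^{c|Y|},\mathbb Ee^{c|Y'|}\le C$ and $\operatorname{Var}(Y\pm Y')\ge\varepsilon/2$. Hölder's inequality gives $\mathbb E|Y\pm Y'|\ge b$ for a constant $b>0$. We claim that for a small constant $\lambda>0$,
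$$\mathbb Ee^{\lambda\min(|x+Y|,|x'+Y'|)}\le\Big(1-\frac{\lambda b}8\Big)\frac{e^{\lambda|x|}+e^{\lambda|x'|}}2+C.\tag{2}$$
By changing signs and swapping the players, assume $x\ge x'\ge0$. If $x+Y<0$ then $|x+Y|\le|Y|$, and similarly for $x'$. These cases contribute at most $C$. Otherwise the minimum equals
$$\frac{x+x'}2+\frac{Y+Y'-|x-x'+Y-Y'|}2\le\frac{x+x'}2+W,\qquad W=\frac{Y+Y'-(Y-Y')_+}2 .$$
Here $\mathbb EW\le-b/4$ and $|W|\le|Y|+|Y'|$. So $\mathbb Ee^{\lambda W}\le1-\lambda b/4+C\lambda^2\le1-\lambda b/8$ for small $\lambda$. Convexity of the exponential now gives (2).

Let $V_j$ be the average of $e^{\lambda|X_j|}$ over the survivors of round $j$. By (2), $\mathbb EV_j\le(1-c)\mathbb EV_{j-1}+C$. Hence
$$\mathbb EV_m\le(1-c)^me^{\lambda|x_0|\sqrt m}+C/c,$$
which is bounded uniformly in $m$. By Markov's inequality, the winner has $|X_m|>r\sqrt m$ with probability at most $Ce^{-\lambda r\sqrt m}$. This proves (1). ∎

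## 4. The solution set up to the capacity

**Proposition 8.** There are constants $\varepsilon,\alpha_0,\alpha_1>0$ such that, outside an event of negligible probability:

(i) $\alpha_0N\le T\le\alpha_1N$.

(ii) $\mu_M$ is $\varepsilon$-spread for every $M$ with $Z_M\ge e^L$.

(iii) For every $M$, $\ c_0(T-M)_+-L\le F_M\le C(T-M)_++3L$.

*Proof.* **Step 1: first moment.** By Lemma 4(a),
$$\mathbb P(T\ge M+k\mid\mathcal F_M)\le Z_Me^{-c_0k}.\tag{3}$$
Taking $M=0$ gives the upper bound in (i), with $\alpha_1=1/c_0$. Taking $k=\lceil(F_M+L)/c_0\rceil$ and a union bound over $M\le\alpha_1N$ gives the lower bound in (iii).

**Step 2: spread sets shrink slowly.** Fix any $\varepsilon>0$. We claim that outside an event of negligible probability,
$$Z_{M'}\ge Z_M\,e^{-C_\varepsilon(M'-M)-L}\tag{4}$$
whenever $M\le M'\le\alpha_1N+1$ and $\mu_M,\dots,\mu_{M'-1}$ are defined and $\varepsilon$-spread.

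Let $\Lambda_a=\min\{L,\log(Z_{a-1}/Z_a)\}$ if $\mu_{a-1}$ is defined and $\varepsilon$-spread, and $\Lambda_a=0$ otherwise. Lemma 7 gives $\mathbb P(\Lambda_a\ge w\mid\mathcal F_{a-1})\le Ce^{-2b\sqrt w}$ for all $w\ge0$ and some constant $b>0$. With $\lambda=b/\sqrt L$ we have $\lambda\Lambda_a\le b\sqrt{\Lambda_a}$, so
$$\mathbb E[e^{\lambda\Lambda_a}\mid\mathcal F_{a-1}]\le1+\lambda\,\mathbb E[\Lambda_ae^{b\sqrt{\Lambda_a}}\mid\mathcal F_{a-1}]\le e^{C_\varepsilon\lambda}.$$
Thus $\sum_{M<a\le M'}\Lambda_a>C_\varepsilon(M'-M)+L$ has probability at most $e^{-b\sqrt L}$. Also $\mathbb P(\Lambda_a=L)$ is negligible. A union bound proves (4).

**Step 3: small $M$.** A Hamming ball of radius $N/20$ has at most $e^{N/5}$ points. So the uniform measure on any set of size at least $e^{N/2}$ is $1/20$-spread. For small enough $\alpha_0$, induction using (4) with $\varepsilon=1/20$ gives $Z_M\ge e^{N/2}$ for all $M\le2\alpha_0N$. This proves the lower bound in (i). It also proves (ii) for $M\le\alpha_0N$ and any $\varepsilon\le1/20$.

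**Step 4: large $M$.** This step rederives the form of strong freezing [GL] that we need. Let $\alpha_0N\le M\le\alpha_1N$. Call a solution *crowded* if another solution lies at a distance in $[d_0,2\varepsilon N]$ from it.

Write $\sigma^I$ for $\sigma$ with the coordinates in $I$ flipped. Apply Lemma 5 with $\eta=1/2$ and
$$R_\sigma=\{x:\sigma\in H(x),\ \sigma^I\notin H(x)\}.$$
Then $Z'$ counts the $\sigma\in S_M$ with $\sigma^I\in S_M$. By Lemma 4(b), the expected fraction of crowded solutions is at most
$$\sum_{d_0\le d\le2\varepsilon N}2\binom Nd e^{-c\alpha_0\sqrt{dN}}\le e^{-c'\sqrt N}.$$
The last bound holds for a small constant $\varepsilon$, because $\binom Nd\le e^{d\log(eN/d)}$ and $\sqrt x\log(e/x)\to0$ as $x\to0$. By Markov's inequality, outside an event of negligible probability the crowded fraction is at most $e^{-c'\sqrt N/2}$ for all these $M$.

A ball of radius $\varepsilon N$ that contains an uncrowded solution contains at most $(N+1)^{d_0}$ solutions. So if $Z_M\ge e^L$, every ball of radius $\varepsilon N$ has $\mu_M$-measure at most
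$$\max\{e^{-c'\sqrt N/2},\ (N+1)^{d_0}e^{-L}\}\le\tfrac12e^{-L/2}.$$
The points not $\varepsilon$-separated from $\sigma$ lie in the two such balls around $\pm\sigma$. This proves (ii).

**Step 5: upper bound in (iii).** Let $M\le T$, and let $M'$ be the first index $\ge M$ with $Z_{M'}<e^L$. Then $M'\le T+1$, so (ii) and (4) give $F_M\le C(T+1-M)+2L$. ∎

From now on, $\varepsilon,\alpha_0,\alpha_1$ are as in Proposition 8. Call a subset $S$ of the cube *regular* if $|S|<e^L$ or its uniform measure is $\varepsilon$-spread. Thus $S_M$ is regular except with negligible probability.

**Remark 9.** Under (J), Proposition 8 holds uniformly in $s\in[0,1]$ if each row is independently a copy of $\xi$ with probability $s$ and a copy of $g$ otherwise. Indeed, the bounds in Lemmas 4 and 7 are preserved under mixing the law of the row. Lemma 5 and the proof above otherwise use only that the rows are i.i.d.

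## 5. Proof of Theorem 1

Put $G_M=\log(e^{2L}+Z_M)$, so that $0\le G_M-F_M\le2L+1$. Define
$$\Delta(S,x)=\log\frac{e^{2L}+|S|}{e^{2L}+|S\cap H(x)|}\in[0,N].$$
If $|S|<e^L$, then $\Delta(S,x)\le e^{-L}$. If $\mu$ is uniform on $S\ne\emptyset$, then $\Delta(S,x)\le-\log\mu(H(x))$. So by Lemma 7, for regular $S$,
$$\mathbb E\Delta(S,\xi)^2\le C,\qquad\mathbb P(\Delta(S,\xi)>L)\text{ is negligible}.\tag{5}$$
For the rest of this section take $L=N^{1/3}$.

**Free energy.** If $M>\alpha_1N$, then $F_M\in[0,N]$ vanishes except with negligible probability, and the claims follow. Let $M\le\alpha_1N$. We use the leave-one-out martingale, as in [T2, NS].

Let $S^{(a)}$ be the solution set of the first $M$ rows with row $a$ omitted, and let $\Delta_a=\Delta(S^{(a)},\xi^a)$. Since $S^{(a)}$ does not depend on $\xi^a$,
$$\mathbb EG_M-G_M=\sum_{a\le M}\big(\mathbb E[\Delta_a\mid\mathcal F_a]-\mathbb E[\Delta_a\mid\mathcal F_{a-1}]\big).$$
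Replace $\Delta_a$ by $\tilde\Delta_a=\Delta_a\mathbf 1\{S^{(a)}\text{ regular},\ \Delta_a\le L\}$. By Proposition 8 and (5), this changes the sum by a variable of negligible $L^1$ norm.

The new martingale differences are bounded by $L$. Their conditional variances are at most $\mathbb E[\tilde\Delta_a^2\mid\mathcal F_{a-1}]\le C$, as one sees by integrating over $\xi^a$ first and using (5). By Freedman's inequality [F], the new sum exceeds $x$ in absolute value with probability at most $2\exp(-cx^2/(N+Lx))$. Hence
$$\mathbb P(|F_M-\mathbb EF_M|>t\sqrt N)\le Ce^{-ct^2}+Ce^{-cN^{1/6}}.\tag{6}$$
Since $0\le F_M\le N$, integration gives $\operatorname{Var}F_M\le CN$.

**Capacity.** Let $m_*$ be an integer median of $T$. By Proposition 8(i), $m_*\in[\alpha_0N,\alpha_1N]$. We have
$$\mathbb EF_{m_*+1}\le C\sqrt N,\qquad\mathbb EF_M\ge\tfrac13\big(c_0(m_*-M)-N^{1/3}\big)\quad\text{for all }M.\tag{7}$$
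The first bound follows from $\mathbb P(F_{m_*+1}=0)\ge1/2$ and the variance bound. The second holds because, with probability at least $1/3$, both $T\ge m_*$ and (iii) hold.

Let $t$ exceed a large constant, and suppose (iii) holds.

* If $T>m_*+t\sqrt N$, then (iii) and (7) give $F_{m_*+1}-\mathbb EF_{m_*+1}\ge ct\sqrt N$.
* If $T<m_*-t\sqrt N$, put $M=\lfloor m_*-t\sqrt N\rfloor$. Then $F_M\le3L$, so (7) gives $\mathbb EF_M-F_M\ge ct\sqrt N$.

Therefore $\mathbb P(|T-m_*|>t\sqrt N)$ satisfies a bound of the form (6). We integrate it, using (3) with $M=0$ for the range $T>\alpha_1N$, and obtain $\mathbb E(T-m_*)^2\le CN$. In particular
$$|\mathbb ET-m_*|\le C\sqrt N,\tag{8}$$
and Theorem 1 follows. ∎

## 6. Proof of Theorem 2

Let $K=[\kappa,\infty)$ and $L=N^{1/3}$. Write $\Phi$ for the standard normal distribution function and $\bar\Phi=1-\Phi$.

**Proposition 10.** Fix $\alpha>0$. Uniformly in $M\ge\alpha N$, $u\ge2L$ and $h\ge0$,
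$$\mathbb P(u\le F_M\le u+h)\le C_\alpha h/\sqrt N+o(1).$$

*Proof.* Let $f(z)$ be $\log z$ clamped to the interval $[u-L,u+h]$. Put
$$v=\frac1{\sqrt{MN}}\sum_{a\le M}\xi^a,\qquad\Gamma=\mathbb E\big[f(Z_{M+1})\langle\xi^{M+1},v\rangle\big].$$
We bound $\Gamma$ from above by exchangeability and from below by monotonicity.

**Step 1: upper bound.** Let $Q=\sum_{a\ne b}\langle\xi^a,\xi^b\rangle$, summed over ordered pairs in $[M+1]$. Then $\mathbb EQ=0$ and $\mathbb EQ^2=2M(M+1)N$. Exchangeability gives $\mathbb E[f(Z_{M+1})Q]=(M+1)\sqrt{MN}\,\Gamma$. Since $f$ takes values in an interval of length $h+L$, Cauchy–Schwarz gives
$$\Gamma\le(h+L)\sqrt{2/(M+1)}.\tag{9}$$

**Step 2: typical solutions are aligned with $v$.** We claim that for some $\beta=\beta(\alpha,\kappa)>0$, with probability $1-o(1)$,
$$|v|\le2,\qquad\|v\|_\infty\le N^{-1/8},\qquad\#\{\sigma\in S_M:\langle v,\sigma\rangle<\beta\sqrt N\}\le Z_M/N.\tag{10}$$
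The first two bounds hold because the $v_i$ are independent, with $\mathbb Ev_i^2=1/N$ and $\mathbb Ev_i^4\le C/N^2$.

For the third, note that $\kappa+\int_\kappa^\infty\bar\Phi=\mathbb E\max(g_1,\kappa)>0$. So we can choose $s>0$, $\eta\in(0,1/2)$ and an integer $k$ with
$$\beta_0:=\kappa+(1-2\eta)^2\,s\sum_{j=1}^k\bar\Phi(\kappa+js)>0.$$
For each $j\le k$, apply Lemma 5 with $R_\sigma=\{x:\langle x,\sigma\rangle\ge(\kappa+js)\sqrt N\}$. By Berry–Esseen we may take $p=(1-2\eta)\bar\Phi(\kappa+js)$.

Every $y\ge\kappa$ satisfies $y\ge\kappa+s\sum_{j\le k}\mathbf 1\{y\ge\kappa+js\}$. Hence all but an expected fraction $Ce^{-cM}$ of the solutions satisfy $\sum_{a\le M}\langle\xi^a,\sigma\rangle/\sqrt N\ge\beta_0M$, that is, $\langle v,\sigma\rangle\ge\beta_0\sqrt M$. Markov's inequality gives (10) with $\beta=\beta_0\sqrt\alpha$.

**Step 3: reduction to a Gaussian row.** Condition on $\mathcal F_M$, and put $\phi(x)=f(xZ_M)-f(Z_M)$ for $x\in[0,1]$. This function is nondecreasing, and $\max(\log x,-N)\le\phi(x)\le0$. Since $\xi$ is centered, $\Gamma=\mathbb E\Gamma'$, where
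$$\Gamma'=\mathbb E_\xi\big[\phi(\mu_M(H(\xi)))\langle\xi,v\rangle\big].$$
If $Z_M<e^L$, then $\phi\equiv0$ and $\Gamma'=0$. We always have $|\Gamma'|\le N|v|$. If $S_M$ is regular, Lemma 7 gives $|\Gamma'|\le C|v|$. Since $\mathbb E|v|^2=1$, the event that $S_M$ is not regular or (10) fails contributes $o(1)$ to $\Gamma$.

So assume that $Z_M\ge e^L$, that $\mu_M$ is $\varepsilon$-spread, and that (10) holds. Fix $w\ge1$, independent of $N$. We make three replacements in $\Gamma'$.

1. Replace $\phi$ by $\phi_w(x)=\phi(\max(x,e^{-w}))$. The difference is at most $\min\{N,(\log(1/x)-w)_+\}$. By Lemma 7 and Cauchy–Schwarz, the error is at most $Ce^{-c\sqrt w}+o(1)$.
2. Replace $\mu_M$ by its conditioning $\mu'$ on $\{\langle v,\sigma\rangle\ge\beta\sqrt N\}$. Since $\phi_w$ is $e^w$-Lipschitz, the error is $O(e^w/N)$.
3. Replace $\xi$ by $g$. The error is $o(1)$ uniformly, as we now check.

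The degree-$q$ Bernstein polynomial of $\phi_w$ is uniformly within $e^w/\sqrt q$ of it, and its coefficients are bounded in terms of $q$ and $w$. So it suffices to show, for each fixed $l$, that
$$\mathbb E\big[\langle\xi,v\rangle\mathbf 1\{\sigma^1,\dots,\sigma^l\in H(\xi)\}\big]-\mathbb E\big[\langle g,v\rangle\mathbf 1\{\sigma^1,\dots,\sigma^l\in H(g)\}\big]\to0$$
uniformly over $\sigma^1,\dots,\sigma^l$ and over $v$ satisfying the first two bounds in (10).

Given any sequence of such data, pass to a subsequence along which the Gram matrix of $v,\sigma^1/\sqrt N,\dots,\sigma^l/\sqrt N$ converges. By Lindeberg's theorem, the inner products of these vectors with $\xi$ and with $g$ have the same Gaussian limit. Its last $l$ marginals are standard normal, so the discontinuities of the indicator form a null set. The first coordinate is bounded in $L^2$. So both expectations have the same limit, as required.

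**Step 4: lower bound.** The map $t\mapsto\mu'(H(g+tv))$ is nondecreasing. Condition on the component of $g$ orthogonal to $v$. It follows that for every bounded nondecreasing $\psi$,
$$\mathbb E_g\big[\psi(\mu'(H(g)))\langle g,v\rangle\big]\ge0.\tag{11}$$
This always applies to $\psi=\phi_w$.

If $u\le F_M\le u+h$, then $\phi_w(x)=\log\max(x,e^{-w})$, because $w\le L$. In this case (11) also applies to $\psi(x)=\phi_w(x)-\max(x,e^{-w})$, and gives
$$\mathbb E_g\big[\phi_w(\mu'(H(g)))\langle g,v\rangle\big]\ge\mathbb E_g\big[\mu'(H(g))\langle g,v\rangle\big]-2e^{-w}\ge\beta\Phi'(\kappa)-2e^{-w}.$$
Here we used $\mathbb E[\mathbf 1\{\sigma\in H(g)\}\langle g,v\rangle]=\Phi'(\kappa)\langle v,\sigma\rangle/\sqrt N$. Altogether, for each fixed $w$,
$$\Gamma\ge\beta\Phi'(\kappa)\,\mathbb P(u\le F_M\le u+h)-Ce^{-c\sqrt w}-o(1).$$
Compare with (9), and let $N\to\infty$ and then $w\to\infty$. ∎

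*Proof of Theorem 2.* We may assume $\delta\le1$ and, by Proposition 8(i), that $x\ge\alpha_0N/2$. Put $M=\lfloor x-\delta\sqrt N-3L/c_0\rfloor$. If $|T-x|\le\delta\sqrt N$ and (iii) holds, then
$$2L\le F_M\le C(\delta\sqrt N+L).$$
By Proposition 10 with $\alpha=\alpha_0/3$, this has probability at most $C\delta+o(1)$. This proves the first claim. A small $\delta$ gives $\operatorname{Var}T\ge cN$.

The first claim also gives $\mathbb P(T\ge m_*+3L/c_0)\ge1/2-o(1)$. So for $\alpha N\le M\le m_*$, (iii) gives $\mathbb P(F_M\ge2L)\ge1/2-o(1)$. By Proposition 10,
$$\mathbb P\big(F_M\ge2L,\ |F_M-\mathbb EF_M|\le\delta\sqrt N\big)\le2C_\alpha\delta+o(1).$$
A small $\delta$ gives $\operatorname{Var}F_M\ge c_\alpha N$. The upper bounds are in Theorem 1. ∎

## 7. Proof of Theorem 3

Take $L=\log^3N$. A *box* is a product of intervals. We use the following special case of a theorem of Fang, Koike, Liu and Zhao.

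**Theorem** ([FKLZ, Theorem 1.1]). *Let $q,n\ge3$. Let $X_1,\dots,X_q$ be independent centered vectors in $\mathbb R^n$ with $\mathbb Ee^{|X_{ij}|/B}\le2$. Suppose the covariance matrix $A$ of $W=q^{-1/2}\sum_iX_i$ has unit diagonal, and all its $3\times3$ principal submatrices have least eigenvalue at least $\lambda>0$. Then for every box $R$,*
$$|\mathbb P(W\in R)-\mathbb P(\mathcal N(0,A)\in R)|\le C_{B,\lambda}\,q^{-1/2}(\log n)^2\sqrt{\log(nq)}\,(\log q)^4.$$

The source states this for closed bounded boxes. Other boxes are increasing limits of those.

The events we need are not boxes, but they become boxes if we resample only one small block of the row at a time.

**Lemma 11.** Let $\sigma^1,\dots,\sigma^n$ be pairwise $\varepsilon$-separated, with $3\le n\le e^L$. For every $k\le n$,
$$\big|\mathbb P(\sigma^1,\dots,\sigma^k\notin H(\xi))-\mathbb P(\sigma^1,\dots,\sigma^k\notin H(g))\big|\le CN^{-1/2}\log^{16}N.$$

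*Proof.* Choose $r>0$ so that every component of $K$ is longer than $2r$. Then, for every $x$, the set $\{y\in[-r,r]:x+y\notin K\}$ is an interval, possibly empty.

Apply Lemma 6 with $m=\lceil C_1L\rceil$, and replace $\xi$ by $g$ one block at a time. Consider the step for block $I$, and condition on the other blocks. Put $Y_j=N^{-1/2}\sum_{i\in I}\xi_i\sigma_i^j$. For large $C_1$, Bernstein's inequality gives
$$\mathbb P\big(\max_j|Y_j|>r\big)\le2ne^{-c\min(m,\sqrt N)}\le e^{-L},$$
and the same bound holds with $g$. By the choice of $r$, the event that $\max_j|Y_j|\le r$ and $\sigma^1,\dots,\sigma^k$ all violate the constraint is a box in $(Y_1,\dots,Y_n)$.

We apply the cited theorem to $X_i=\xi_i(\sigma^1_i,\dots,\sigma^n_i)$, $i\in I$. To check its hypothesis, take any three of the points. At each $i\in I$, their three signs equal $\pm z$ for one of the four *types* $z=(1,\pm1,\pm1)$. Any two types together make up the agreement set or the disagreement set of one of the three pairs. So at most one type $z_0$ has frequency below $\varepsilon/8$ in $I$.

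Since $\sum_zzz^{\mathsf T}=4\,\mathrm{Id}$, the corresponding $3\times3$ covariance matrix is at least
$$\tfrac\varepsilon8\big(4\,\mathrm{Id}-z_0z_0^{\mathsf T}\big)\succeq\tfrac\varepsilon8\,\mathrm{Id}.$$
Each step therefore changes the probability by at most $2e^{-L}+C\sqrt{m/N}\,L^{5/2}\log^4N$. Summing over the $m$ blocks proves the lemma. ∎

**The upper bound.** We first show that for regular $S$,
$$|\mathbb E\Delta(S,\xi)-\mathbb E\Delta(S,g)|\le CN^{-1/2}\log^{19}N.\tag{12}$$
If $|S|<e^L$, both terms are at most $e^{-L}$. Otherwise let $\mu$ be uniform on $S$, and let $\theta=|S|/(e^{2L}+|S|)$. We expand the logarithm, as [NS] do at positive temperature:
$$\Delta(S,x)=\sum_{k\ge1}\frac{\theta^k}k\big(1-\mu(H(x))\big)^k,\qquad\sum_{k\ge1}\frac{\theta^k}k\le N.$$
Put $n=\lfloor e^{L/10}\rfloor$. The terms with $k>n$ have total expectation at most $N\,\mathbb E(1-\mu(H(\xi)))^n$. This is negligible by Lemma 7 with $w=L/20$, and likewise for $g$.

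For $k\le n$, the quantity $\mathbb E(1-\mu(H(\xi)))^k$ is the probability that the first $k$ of $n$ independent samples from $\mu$ lie outside $H(\xi)$. The samples are pairwise $\varepsilon$-separated except with probability $n^2e^{-L/2}$, which is negligible. Lemma 11 and $\sum_{k\le n}1/k\le L$ now give (12).

Let $\mathbb E_s$ denote expectation when $S_M$ is built from the mixed rows of Remark 9. Differentiating the product measure gives
$$\frac d{ds}\mathbb E_sG_M=M\,\mathbb E_s\big[\Delta(S_{M-1},g)-\Delta(S_{M-1},\xi)\big].$$
The set $S_{M-1}$ is regular except with negligible probability, uniformly in $s$, and $\Delta\le N$. Integrating over $s$ and using (12), we get
$$|\mathbb EF_M-\mathbb EF^g_M|\le C\sqrt N\log^{19}N\tag{13}$$
for $M\le\alpha_1N$. For larger $M$, both expectations are negligible.

Let $m_*^g$ be an integer median of $T^g$. Apply (13) at $M=m^g_*+1$, and use (7) for each model. This gives $m_*-m_*^g\le C\sqrt N\log^{19}N$. The reverse inequality is proved in the same way. By (8), the same bound holds for $|\mathbb ET-\mathbb ET^g|$.

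**Optimality.** Let $\nu$ be Rademacher and $N$ even. Let $Z_M,T$ refer to $K=[0,\infty)$, and let $Z'_M,T'$ refer to $(0,\infty)$, with the same rows. Apply Lemma 5 with $\eta=1/2$ and $R_\sigma=\{x:\langle x,\sigma\rangle=0\}$, so that $p\ge c/\sqrt N$. It gives $\mathbb E[Z'_M/Z_M]\le2e^{-cM/\sqrt N}$.

Take $\alpha_0,\alpha_1$ valid for both models. With probability $1-o(1)$, we have $Z_M\ge e^{c\sqrt N}Z'_M$ for all $M\in[\alpha_0N,\alpha_1N]$, and $T'$ lies in this range. Then $F_{T'}\ge c\sqrt N$, and Proposition 8(iii) gives $T-T'\ge c'\sqrt N$.

Since $T\ge T'$ always, $\mathbb ET-\mathbb ET'\ge c'\sqrt N/2$. With Gaussian rows the two capacities coincide almost surely. So one of $\mathbb ET,\mathbb ET'$ differs from $\mathbb ET^g$ by at least $c'\sqrt N/4$. ∎
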